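\documentclass[11pt,reqno,letterpaper]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[T1]{fontenc}
\usepackage[margin=1in]{geometry}
\usepackage[hidelinks]{hyperref}

\newcommand{\E}{\mathbb E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cP}{\mathcal P}
\newcommand{\cS}{\mathcal S}
\newcommand{\bx}{\mathbf x}
\newcommand{\by}{\mathbf y}
\newcommand{\bw}{\mathbf w}
\newcommand{\val}{\operatorname{val}}
\newcommand{\im}{\operatorname{im}}
\newcommand{\NR}{Ne\v{s}et\v{r}il--R\"odl}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}

\begin{document}

\title{A quantitative Ne\v{s}et\v{r}il--R\"odl theorem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the \NR{} theorem with bounds comparable to those in Ramsey's theorem.
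For every graph $H$ on $k$ vertices, we construct a graph with the same clique
number and $2^{\operatorname{poly}(k,r)}$ vertices in which every $r$-colouring
of the edges has a monochromatic induced copy of $H$. The classical proofs give
towers whose height grows with $k$. For arbitrary ordered relational structures
with forbidden irreducible substructures, and colourings of the copies of an
$a$-vertex structure, we obtain a tower of height $a+O(\log a)$. The leading
term is best possible. The proofs use neither amalgamation nor the Hales--Jewett
theorem. They rest on a union bound over fingerprints, similar to one recently used by Carenini, Seth,
and Yoshida to characterize one-sided testability.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Restricted Ramsey graphs}

All graphs, hypergraphs, and structures below are finite. We write $\omega(H)$
for the clique number of $H$. The Ramsey number $R_s(k;r)$ is the least $R$ such
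that every $r$-colouring of the $s$-subsets of $[R]$ is constant on the
$s$-subsets of some $k$-set. The number of colours $r$ is always at least two.

\begin{defn}[Restricted Ramsey number]\label{def:F}
For a graph $H$, let $F(H;r)$ be the least order of a graph $G$ such that
\begin{enumerate}[label=\textnormal{(\roman*)}]
\item $\omega(G)=\omega(H)$, and
\item every $r$-colouring of $E(G)$ is constant on the edges of some induced
copy of $H$.
\end{enumerate}
\end{defn}

Folkman \cite{Fol} proved that $F(K_k;2)$ is finite, and Ne\v{s}et\v{r}il and
R\"odl \cite{NR76} proved that $F(H;r)$ is finite for all $H$ and $r$. They went
on to treat ordered relational structures and colourings of arbitrary
substructures \cite{NR77}; a version with no analogue of (i) was found
independently by Abramson and Harrington \cite{AH}. The \NR{} theorem is the
starting point of structural Ramsey theory; see \cite{HN}.

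How large must such a Ramsey graph be? Good answers are known in special cases.
R\"odl, Ruci\'nski, and Schacht \cite{RRS} obtained a singly exponential bound
for cliques, which Balogh and Samotij \cite{BS} improved to
$F(K_k;r)\leq\exp(O(rk^3\log r))$. If (i) is dropped, Arag\~ao, Campos, Dahia,
Filipe, and Marciano \cite{ACDFM} give a bound exponential in $|V(H)|$, and
Conlon, Dellamonica, La Fleur, R\"odl, and Schacht \cite{CDLRS} treat
hypergraphs. For vertex colourings, polynomial bounds are due to Dudek,
Ramadurai, and R\"odl \cite{DRR}. For general $H$, however, we know of no earlier
bound on $F(H;r)$ by a tower of fixed height, even when $r=2$ and $H$ is
triangle-free.

We prove a singly exponential bound for all graphs, and a bound of asymptotically
optimal tower height for the full structural theorem.

\subsection{From amalgamation to fingerprints}

The standard proof of the \NR{} theorem is the partite construction
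\cite{NR81,NR89}. It starts from an unrestricted Ramsey object and performs one
amalgamation for each of its edges, or each of its coloured substructures. Every
step costs at least an exponential. The number of steps is itself governed by a
Ramsey number, and so is the height of the resulting tower.

The bounds for cliques come instead from random graphs, analysed with the
hypergraph containers of Balogh, Morris, and Samotij \cite{BMS} and Saxton and
Thomason \cite{ST}. They exploit a range of densities in which $G(n,p)$ is Ramsey
for $K_k$ while copies of $K_{k+1}$ are still rare. A general graph has no such
range. For instance, by the time $G(n,p)$ contains $K_{10,10}$, each of its edges
lies in many triangles.

A related sampling argument appears in the work of Carenini, Seth, and Yoshida \cite{CSY} on
property testing. They show that the independent sets of a dense hypergraph of
local obstructions are controlled by the links of a few pivots. The pivots form a
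short \textit{fingerprint}, and a union bound over fingerprints shows that a
random sample inherits the obstructions. The loss is polynomial, where regularity
would lose a tower.

We use a similar union bound to thin out a Ramsey object repeatedly. The obstructions
are monochromatic copies, and the sample is a sparse random relation. We
need a weighted sampling theorem
with a small additive error, which we prove from scratch.

\subsection{Sparse relations}

Our first result is the following.

\begin{thm}[Restricted Ramsey graphs of exponential order]\label{thm:graphs}
There is an absolute constant $C$ such that every graph $H$ on $k$ vertices
satisfies
\[
F(H;r)\leq\exp\bigl(Cr^7k^{26}\log(rk)\bigr).
\]
\end{thm}

Complete bipartite graphs show that $2^{\Omega(k)}$ vertices can be necessary,
even for triangle-free $H$. The construction is assembled from many copies of one
object.

\begin{defn}[Sparse relation]
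Let $s\geq2$ and $n=m^3$. An \textup{$m$-sparse $s$-ary relation} is a list $T$
of $mn^{s-1}$ elements of $[n]^s$, repetitions allowed, in which any prescribed
values of any $s-1$ coordinates occur at most $2m$ times. We write $t\sim T$ for
a uniformly random entry of the list.
\end{defn}

A \textit{cylinder intersection} in $[n]^s$ is an intersection of $s$ sets, where
membership in the $j$th set does not depend on the $j$th coordinate. For $s=2$ it
is a rectangle. A \textit{mixture} is a convex combination of indicator functions
of cylinder intersections.

\begin{thm}[Sparse sampling]\label{thm:sampling}
Let $s\geq2$, $0<\varepsilon<1$, and $m\geq100s^2r^3\varepsilon^{-4}$. There is
an $m$-sparse $s$-ary relation $T$ such that all mixtures $\Phi_1,\dots,\Phi_r$
satisfy
\[
\E_{t\sim T}\min_{c\in[r]}\Phi_c(t)\geq
\E_{t\in[n]^s}\min_{c\in[r]}\Phi_c(t)-2\varepsilon .
\]
\end{thm}

In the application, $\Phi_c(t)$ is the density of monochromatic copies that the
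edge $t$ would complete if it received colour $c$. The theorem then says that
restricting one edge of each copy to $T$ hardly helps the colouring.

The vertices of our graph have many coordinates, and its edges are divided into
polynomially many \textit{levels}. Each level requires certain pairs of
coordinates to lie in $T$. We look for a copy of $H$ whose edges have distinct
levels, so that Theorem~\ref{thm:sampling} removes these requirements one at a
time, until only Ramsey's theorem is left. Sparseness controls the cliques. Two
vertices can tell from their own coordinates whether they might have a common
neighbour through an unwanted pair of levels. This is rare, and when it happens
we leave them nonadjacent.

Several ingredients have predecessors. Handling one edge at a time goes back to
R\"odl and Ruci\'nski \cite{RR}, and the comparison with a dense model is in the
spirit of Conlon and Gowers \cite{CG}. Vertices that carry lists of their
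potential neighbours appear in the universal graphs of H\"aggkvist and Hell
\cite{HH}. The levels are arranged by the method of Dudek and R\"odl \cite{DR}.

\subsection{Beyond graphs}

A clique in an $s$-uniform hypergraph is a vertex set all of whose $s$-subsets
are edges. With this convention Definition~\ref{def:F} applies to hypergraphs,
and so does our proof.

\begin{thm}[Uniform hypergraphs]\label{thm:hypergraphs}
There is an absolute constant $C$ with the following property. Let $s\geq2$, and
let $H$ be an $s$-uniform hypergraph with $k$ vertices and $h\geq1$ edges. Then
\[
\log F(H;r)\leq Cs^2r^6h^{12}\bigl(k\log R_s(k;r)+h\log(rh)\bigr).
\]
\end{thm}

Theorem~\ref{thm:graphs} follows, since $h\leq k^2$ and $R_2(k;r)\leq r^{rk}$,
and edgeless graphs are trivial.

We turn to the structural theorem. An \textit{ordered structure} is a linearly
ordered vertex set with a family of relations of positive arities, indexed by a
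fixed signature. An \textit{embedding} is an increasing isomorphism onto an
induced substructure, and its image is a \textit{copy}. A structure is
\textit{irreducible} if every two distinct vertices lie together in a tuple of
some relation. The order does not count as a relation.

\begin{defn}[Structural Ramsey number]
For ordered structures $A$ and $B$, let $N(A,B;r)$ be the least number of
vertices of an ordered structure $C$ such that
\begin{enumerate}[label=\textnormal{(\roman*)}]
\item every irreducible induced substructure of $C$ embeds in $B$, and
\item for every $r$-colouring of the copies of $A$ in $C$, there is a copy of $B$
in which all copies of $A$ have the same colour.
\end{enumerate}
\end{defn}

The \NR{} theorem states that $N(A,B;r)$ is finite. Put $\exp_0(x)=x$ and
$\exp_{j+1}(x)=2^{\exp_j(x)}$.

\begin{thm}[Quantitative \NR{} theorem]\label{thm:structures}
Let $A$ and $B$ be ordered structures with $a\geq1$ and $k\geq a$ vertices,
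respectively, and let $t=\lceil\log_2(a+1)\rceil$. Then
\[
N(A,B;r)\leq\exp_{4t+4}\bigl(R_a(k;r)\bigr).
\]
\end{thm}

The bound does not depend on the signature. In the proof, we first allow
information to be stored on sets of vertices, in which case both requirements are
easy to meet. Sparse relations then move the information from each set to its two
halves. After $t$ rounds it all resides on single vertices.

\subsection{Applications}

Theorem~\ref{thm:structures} covers every class defined by forbidden irreducible
substructures. In particular, it applies to colourings of triangles, or of larger
cliques, in graphs of bounded clique number. Together with the classical lower
bounds for $R_a(k;r)$, it also shows that the tower height needed in the \NR{}
theorem is $(1+o(1))a$.

Two gaps remain. We have not optimized the exponent in Theorem~\ref{thm:graphs};
for cliques it is weaker than \cite{BS}, and we do not address the conjecture
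$F(K_k;2)\leq2^{O(k)}$ from \cite{CFS}. We also do not know whether the term
$O(\log a)$ in the tower height can be removed.

\subsection{Organization of the paper}

Part~1 proves the sampling theorem and the bounds for graphs and uniform
hypergraphs. Part~2 proves Theorem~\ref{thm:structures}, and needs only
Lemma~\ref{lem:counting} from Part~1. Part~3 records the applications.

\part{Graphs and uniform hypergraphs}

\section{Fingerprints and sparse sampling}

We start with the union bound, which serves both parts of the paper.

\begin{lem}[Counting over fingerprints]\label{lem:counting}
Let $s\geq2$, $D\geq1$, $\varepsilon>0$,
$m\geq\max\{100s^2,D/\varepsilon^2\}$, and $n=m^3$. Let $\cF$ be a family of at
most $\exp(Dn^{s-1})$ functions $[n]^s\to[0,1]$. Then there is an $m$-sparse
$s$-ary relation $T$ such that
$\E_{t\sim T}\psi(t)\geq\E_{t\in[n]^s}\psi(t)-\varepsilon$ for every
$\psi\in\cF$.
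\end{lem}

\begin{proof}
Choose the entries of $T$ independently and uniformly. Prescribed values of $s-1$
coordinates occur a binomial number of times with mean $m$. By Chernoff's
inequality, $T$ fails to be $m$-sparse with probability at most
$sn^{s-1}e^{-m/3}<1/2$. By Hoeffding's inequality, some $\psi$ violates the
conclusion with probability at most
$\exp((D-2\varepsilon^2m)n^{s-1})\leq1/e$.
\end{proof}

There are too many mixtures to apply this directly. We replace each by a short
fingerprint, chosen at random as in Maurey's empirical method \cite{Pis}.

\begin{proof}[Proof of Theorem~\ref{thm:sampling}]
Put $d=\lceil r^2/\varepsilon^2\rceil$. A fingerprint is an array
$(K_{c,i})_{c\in[r],i\in[d]}$ of cylinder intersections. It determines the
function
\[
\psi(t)=\min_{c\in[r]}\frac1d\sum_{i=1}^d\mathbf 1_{K_{c,i}}(t).
\]
There are at most $2^{rdsn^{s-1}}$ fingerprints. Take $T$ from
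Lemma~\ref{lem:counting} for these functions, with $D=rds$.

Given mixtures $\Phi_1,\dots,\Phi_r$, write $\Phi=\min_c\Phi_c$. Draw the sets
$K_{c,i}$ independently from the convex combination defining $\Phi_c$. For each
fixed $t$, the $c$th average above has mean $\Phi_c(t)$ and variance at most
$1/(4d)$. Hence $\E|\psi(t)-\Phi(t)|\leq r/(2\sqrt d)\leq\varepsilon/2$, and
some fingerprint satisfies
\[
\E_{t\sim T}|\psi(t)-\Phi(t)|+\E_{t\in[n]^s}|\psi(t)-\Phi(t)|\leq\varepsilon .
\]
The theorem follows from the choice of $T$.
\end{proof}

\section{Restricted Ramsey hypergraphs}

In this section we prove Theorem~\ref{thm:hypergraphs}. Let $V(H)=[k]$, write
each edge as $e=(e_1<\dots<e_s)$, and put $R=R_s(k;r)$.

\subsection{Levels and patterns}

Choose a prime $q$ with $16rh^2\leq q\leq32rh^2$. We use a generalized quadrangle
of order $(q,q)$, which has the following standard properties \cite{PT}. It has
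$L=(q+1)(q^2+1)$ points and $L$ lines. Each line has $q+1$ points, and each point
is on $q+1$ lines. Two points lie on at most one line, and any three pairwise
collinear points lie on a single line. The second largest singular value of the
incidence matrix is $\sqrt{2q}$.

We call the points \textit{levels}. Each line $\beta$ will carry a map
$\rho_\beta:\beta\to E(H)$. A \textit{pattern} is a map $p$ from $E(H)$ to some
line $\beta$ such that $\rho_\beta(p(e))=e$ for every $e$. Patterns are
injective, and the set $\cP$ of patterns has size at most $L^h$.

\begin{lem}[Transversal patterns]\label{lem:patterns}
The maps $\rho_\beta$ can be chosen so that the following holds. Whenever each
$A_e$, $e\in E(H)$, is a set of at least $L/r$ levels, some pattern $p$ satisfies
$p(e)\in A_e$ for all $e$.
\end{lem}

\begin{proof}
Let $A$ be a set of $\mu L$ levels with $\mu\geq1/r$. The singular value bound
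gives
\[
\sum_\beta\bigl(|A\cap\beta|-\mu(q+1)\bigr)^2\leq2q\mu L.
\]
Thus at most $8rL/q\leq L/(2h)$ lines meet $A$ in fewer than $\mu(q+1)/2$ points.
Consequently, for any family $(A_e)$ as in the statement, at least $L/2$ lines
meet every $A_e$ in at least $8h^2$ points.

Choose all values $\rho_\beta(\ell)$ independently and uniformly. Each of these
lines fails to carry a suitable pattern with probability at most
$h(1-1/h)^{8h^2}\leq e^{-7h}$, independently of the others. There are at most
$2^{hL}$ families, and $2^{hL}e^{-7hL/2}<1$.
\end{proof}

Fix such maps. A \textit{port} is a pair $(\ell,i)$, where $\ell$ is a level and
$i\in[s]$. Ports $(\ell,i)$ and $(\ell',i')$ \textit{agree} if $\ell$ and $\ell'$
are distinct points of a line $\beta$ and
$\rho_\beta(\ell)_i=\rho_\beta(\ell')_{i'}$. A \textit{clash} is a set
$\pi=\{\alpha,\alpha'\}$, where the ports $\alpha$ and $\alpha'$ do not agree. We
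allow $\alpha=\alpha'$, so every singleton is a clash. A \textit{constraint} is a
pair $\gamma=(\pi,\alpha)$, where $\pi$ is a clash and $\alpha=(\ell,i)\in\pi$;
its level is $\ell$. There are at most $g=(sL)^2$ constraints and at most $g$
clashes.

\subsection{The construction}

Set
\[
\delta=\frac1{\binom Rk|\cP|},\qquad
\varepsilon=\frac{\delta}{4g},\qquad
m=\bigl\lceil100s^2k^sr^3\varepsilon^{-4}\bigr\rceil,\qquad n=m^3,
\]
and let $T$ be given by Theorem~\ref{thm:sampling}.

A vertex $x$ of $G$ consists of an index in $[R]$, a value $b_\pi(x)\in[n]$ for
every clash $\pi$, and a value $u_\gamma(x)\in[n]$ for every constraint $\gamma$.
We consider only sets of vertices with distinct indices, and identify each with
the tuple listing it by increasing index.

Let $\gamma=(\pi,(\ell,i))$. For an $s$-tuple $\bx=(x_1,\dots,x_s)$, put
\[
\gamma(\bx)=\bigl(u_\gamma(x_1),\dots,u_\gamma(x_{i-1}),\,b_\pi(x_i),\,
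u_\gamma(x_{i+1}),\dots,u_\gamma(x_s)\bigr).
\]
For an $(s-1)$-tuple $\by$, let $N_\gamma(\by)$ be the set of $b\in[n]$ whose
insertion in position $i$ turns $(u_\gamma(y_1),\dots,u_\gamma(y_{s-1}))$ into an
entry of $T$. Then $|N_\gamma(\by)|\leq2m$.

We say that $\bx$ \textit{has level $\ell$} if $\gamma(\bx)\in T$ for every
constraint $\gamma$ of level $\ell$. It is \textit{blocked} if
\[
N_{(\pi,\alpha)}(\by)\cap N_{(\pi,\alpha')}(\by')\neq\emptyset
\]
for some clash $\pi=\{\alpha,\alpha'\}$ and some distinct $(s-1)$-subsets
$\by,\by'$ of $\bx$. The edges of $G$ are the $s$-tuples that have at least one
level and are not blocked.

\begin{lem}[Cliques]\label{lem:cliques}
We have $\omega(G)\leq\omega(H)$.
\end{lem}

\begin{proof}
Since $\omega(H)\geq s$, it suffices to consider a clique $K$ of $G$ with
$|K|>s$. Choose a level $\ell(f)$ of each $s$-subset $f$ of $K$. Call two such
subsets adjacent if they share $s-1$ vertices.

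Suppose that $f$ and $f'$ are adjacent and that $x\in f\cap f'$ has position $i$
in $f$ and position $i'$ in $f'$. Then the ports $\alpha=(\ell(f),i)$ and
$\alpha'=(\ell(f'),i')$ agree. Otherwise they form a clash $\pi$ with
\[
b_\pi(x)\in N_{(\pi,\alpha)}(f\setminus\{x\})\cap
N_{(\pi,\alpha')}(f'\setminus\{x\}),
\]
and the edge $(f\cup f')\setminus\{x\}$ would be blocked.

In particular, $\ell(f)$ and $\ell(f')$ are distinct points of a line
$\beta(f,f')$. If $f,f',f''$ are pairwise adjacent, their levels are pairwise
collinear, so $\beta(f,f')=\beta(f,f'')$. The neighbours of $f$ form a connected
graph, namely the Cartesian product of $K_s$ and $K_{|K|-s}$. Hence $\beta(f,f')$
does not depend on $f'$. As the adjacency graph is connected, all these lines are
equal to one line $\beta$.

Map each $f$ increasingly onto the edge $\rho_\beta(\ell(f))$ of $H$. Agreement
of ports says that the maps of adjacent sets coincide on their intersection. The
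$s$-sets containing a given vertex are connected under adjacency, so these maps
are restrictions of one map $K\to V(H)$. It sends every $s$-subset bijectively
onto an edge. It is therefore injective, and its image is a clique.
\end{proof}

\subsection{Removing the constraints}

Consider a pattern $p$ and vertices $x_1,\dots,x_k$ with increasing indices,
whose coordinates $b_\pi(x_v)$ and $u_\gamma(x_v)$ we regard as variables. Write
$\bx_e=(x_{e_1},\dots,x_{e_s})$.

\begin{lem}[Disjoint variables]\label{lem:disjoint}
The tuples $\gamma(\bx_e)$, where $e\in E(H)$ and $\gamma$ has level $p(e)$,
involve pairwise disjoint sets of variables.
\end{lem}

\begin{proof}
Since $p$ is injective, each constraint occurs for at most one edge, so no
variable $u_\gamma(x_v)$ is used twice. Suppose that $b_\pi(x_v)$ is used twice.
Then $\pi$ consists of distinct ports $(p(e),i)$ and $(p(e'),i')$ with
$e_i=e'_{i'}=v$. This forces $e\neq e'$, so the two ports agree, which is
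impossible for a clash.
\end{proof}

For a set $\Gamma$ of constraints we may therefore define the following
experiment. Choose a pattern $p$ and an increasing map $\iota:[k]\to[R]$
uniformly and independently, and give $x_v$ the index $\iota(v)$. For every edge
$e$ and every $\gamma\in\Gamma$ of level $p(e)$, draw $\gamma(\bx_e)\sim T$. Draw
the remaining variables uniformly from $[n]$. All these draws are independent.

A \textit{levelled colouring} $\chi$ consists of an $r$-colouring $\chi_\ell$ of
all $s$-tuples for each level $\ell$. Let $\val(\Gamma)$ be the minimum, over
$\chi$, of the probability that $\chi_{p(e)}(\bx_e)$ is the same for all
$e\in E(H)$.

\begin{lem}[No constraints]\label{lem:dense}
We have $\val(\emptyset)\geq\delta$.
\end{lem}

\begin{proof}
The experiment can be run by first choosing a uniformly random vertex of each
index, and then choosing $\iota$ and $p$. Fix $\chi$ and the $R$ chosen vertices.
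Give each $s$-set of them a colour that it receives under at least $L/r$ of the
colourings $\chi_\ell$. By the choice of $R$, there are $\iota$ and $c$ such that
every set $A_e=\{\ell:\chi_\ell(\bx_e)=c\}$ has size at least $L/r$.
Lemma~\ref{lem:patterns} shows that at least one of the $1/\delta$ pairs
$(\iota,p)$ is monochromatic.
\end{proof}

\begin{lem}[One constraint]\label{lem:one}
If $\gamma\in\Gamma$, then
$\val(\Gamma)\geq\val(\Gamma\setminus\{\gamma\})-2\varepsilon$.
\end{lem}

\begin{proof}
Let $\chi$ attain $\val(\Gamma)$, and let $\ell$ be the level of $\gamma$. We
shall change only $\chi_\ell$. If $p$ does not use $\ell$, then the two
experiments coincide and $\chi_\ell$ is irrelevant. So condition on the event
that $p(e)=\ell$ for some edge $e$, which is unique.

Put $t=\gamma(\bx_e)$. Let the \textit{pivot} $\xi$ consist of $\iota$, $p$, and
all variables other than the entries of $t$. By Lemma~\ref{lem:disjoint}, the
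pivot is independent of $t$ and has the same law in both experiments. We have
$t\sim T$ in the experiment for $\Gamma$, and $t$ is uniform in the other. Let
$\bw$ be the tuple $\bx_e$ with the entries of $t$ erased. This is a function of
$\xi$. The erased positions depend only on $\gamma$, so every $s$-tuple of
vertices is uniquely of the form $(\bw,t)$.

For a colour $c$, the \textit{link} $K_c(\xi)$ is the set of $t\in[n]^s$ for
which $\chi_{p(e')}(\bx_{e'})=c$ for all $e'\neq e$. Each such $e'$ misses a
vertex of $e$, so its colour does not depend on the corresponding entry of $t$.
Thus $K_c(\xi)$ is a cylinder intersection, and
\[
\Phi^{\bw}_c(t)=\Pr\nolimits_\xi\bigl[t\in K_c(\xi)\mid\bw\bigr]
\]
is a mixture that does not depend on $\chi_\ell$.

Given $\bw$, the experiment for $\Gamma$ is monochromatic with probability
\[
\E_{t\sim T}\Phi^{\bw}_{\chi_\ell(\bw,t)}(t)
\geq\E_{t\sim T}\min_c\Phi^{\bw}_c(t)
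\geq\E_{t\in[n]^s}\min_c\Phi^{\bw}_c(t)-2\varepsilon .
\]
Redefine $\chi_\ell(\bw,t)$ to be a colour attaining the minimum. The last
expectation is then the conditional probability that the experiment for
$\Gamma\setminus\{\gamma\}$ is monochromatic. Averaging over $\bw$ completes the
proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:hypergraphs}]
Take an $r$-colouring of $E(G)$, extend it arbitrarily to all $s$-tuples, and use
it at every level. Run the experiment with all constraints. Every $\bx_e$ has
level $p(e)$. By Lemmas~\ref{lem:dense} and~\ref{lem:one}, these tuples all have
the same colour with probability at least $\delta-2g\varepsilon=\delta/2$.

We now bound the probability that $x_1,\dots,x_k$ fail to induce $H$. Fix $\iota$
and $p$. By sparseness, any proper subset of the entries of $t\sim T$ has density
at most $2$ with respect to the uniform distribution.

First consider an event $N_\gamma(\by)\cap N_{\gamma'}(\by')\neq\emptyset$ from
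the definition of blocking. It involves only the coordinates $u_\gamma$ and
$u_{\gamma'}$. These meet at most two of the tuples drawn from $T$, each in a
proper subset, so their joint density is at most $4$. Under the uniform
distribution, choose $z\in\by'\setminus\by$ and reveal all variables except
$u_{\gamma'}(z)$. There are at most $2m$ elements of $N_\gamma(\by)$, and each
lies in $N_{\gamma'}(\by')$ for at most $2m$ values of $u_{\gamma'}(z)$. The
event therefore has probability at most $16m^2/n=16/m$ in the experiment.

Next let $f$ be a non-edge of $H$ and let $\ell$ be a level. Put
$\alpha=(\ell,1)$ and $\gamma=(\{\alpha\},\alpha)$. The only tuple drawn from $T$
that can share a variable with $\gamma(\bx_f)$ is $\gamma(\bx_e)$ with
$p(e)=\ell$, and the shared variables form a proper subset because $e\neq f$.
Hence $\bx_f$ has level $\ell$ with probability at most $2m/n$.

Summing over all choices, the failure probability is at most
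\[
k^s\Bigl(\frac{16s^2g}{m}+\frac{2L}{m^2}\Bigr)
\leq\frac{17s^2k^sg}{m}\leq g\varepsilon=\frac\delta4 .
\]
So $G$ contains a monochromatic induced copy of $H$. Together with
Lemma~\ref{lem:cliques}, this also gives $\omega(G)=\omega(H)$. Finally,
$|V(G)|\leq Rn^{2g}$, where $g=O(s^2r^6h^{12})$ and
$\log n=O(k\log R+h\log(rh))$.
\end{proof}

\part{Relational structures}

In Part~1 each constraint was visible to a single coloured tuple of the copy.
When copies of $A$ overlap, this is no longer so. We instead add the sparse
relations successively, each polynomially larger than everything before it, and
use entire colouring rules as fingerprints.

\section{Schemes}

Fix $A$ and $B$ as in Theorem~\ref{thm:structures}, with $V(B)=[k]$. We may
assume that $k>a$ and that $B$ contains a copy of $A$, since otherwise $C=B$
works. Put $R=R_a(k;r)$. A \textit{placement} is an increasing map
$\iota:[k]\to[R]$, and a \textit{cell} is an $a$-subset of $[R]$.

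\begin{defn}[Scheme]
A \textup{scheme} $\cS$ is a joint distribution of a placement $\iota$ and
finitely many variables $Y_j$, $j\in J$. Each $Y_j$ has a finite range $\Omega_j$
and a nonempty \textup{location} $F_j\subseteq[R]$. The \textup{width} of $\cS$
is $\max_j|F_j|$, and its \textup{volume} is $\prod_j|\Omega_j|$. An
\textup{outcome} is a value of $(\iota,(Y_j)_{j\in J})$ with positive
probability.
\end{defn}

The \textit{view} of a cell $X$ is $(Y_j:F_j\subseteq X)$. A \textit{strategy}
$\chi$ assigns to every cell a function from its views to $[r]$. Let
$\operatorname{Mono}(\chi)$ be the event that all cells $\iota(A')$, where $A'$
is a copy of $A$ in $B$, receive the same colour. Put
\[
\val(\cS)=\min_\chi\Pr[\operatorname{Mono}(\chi)].
\]
Duplicating a variable, or merging variables with the same location, does not
change the value. Deleting a variable cannot decrease it. Conditioning on an
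event of probability at least $1-\eta$ decreases it by at most $\eta$.

For an integer $M\geq\max\{rR^a,20\}$, we call $\cS$ \textit{$M$-bounded} if its
number of variables and its volume are at most $M$ and $\val(\cS)\geq1/M$. An
event is \textit{visible from} $W\subseteq[R]$ if it is determined by the
variables located inside $W$.

\begin{lem}[Planting a sparse relation]\label{lem:plant}
Let $\cS$ have volume at most $P$, where $P\geq\max\{rR^a,20\}$ is an integer.
Let $U,W,W'\subseteq[R]$ be nonempty, and let $E$ and $E'$ be disjoint events,
visible from $U\cup W$ and $U\cup W'$, respectively. Put $m=P^5$ and $n=m^3$.
There is an $m$-sparse binary relation $T$ with the following property.

Add variables $b,u,u'\in[n]$ with locations $U,W,W'$. Given the old outcome, draw
$(b,u)\sim T$ if $E$ holds, draw $(b,u')\sim T$ if $E'$ holds, and draw the
remaining new variables independently and uniformly. The resulting scheme has
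volume at most $P^{46}$ and value at least $\val(\cS)-2/P$. Moreover, with
probability at least $1-1/P$,
\begin{enumerate}[label=\textnormal{(\roman*)}]
\item $(b,u)\in T$ only if $E$ holds, and
\item there is no $b_0$ with $(b_0,u)\in T$ and $(b_0,u')\in T$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $\Sigma$ be the set of strategies for $\cS$, so that $\ln|\Sigma|\leq P^2$.
For $\sigma,\tau\in\Sigma$, put
\[
\phi(\sigma,\tau)=\min_\rho\Pr[E\cap\operatorname{Mono}(\rho)],
\]
where $\rho\in\Sigma$ must equal $\sigma$ on the cells not containing $W$, and
must equal $\tau$ on the cells containing $W$ but not $U$. Define $\phi'$ in the
same way from $E'$ and $W'$. Let $\cF$ consist of the functions
$\phi(f(\cdot),g(\cdot))$ and $\phi'(f(\cdot),g(\cdot))$ on $[n]^2$, over all
$f,g:[n]\to\Sigma$. Then $|\cF|\leq2|\Sigma|^{2n}\leq\exp(3P^2n)$. Take $T$ from
Lemma~\ref{lem:counting} with $\varepsilon=1/P$.

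Let $\chi$ be a strategy for the new scheme. Fixing the three new values turns it
into a strategy $\chi^{b,u,u'}\in\Sigma$. For fixed $u'$, the fingerprints of $b$
and $u$ are
\[
f(b)=\chi^{b,1,u'},\qquad g(u)=\chi^{1,u,u'}.
\]
A cell not containing $W$ does not see $u$, and a cell not containing $U$ does
not see $b$. Hence $\phi(f(b),g(u))$ is the minimum of
$\Pr[E\cap\operatorname{Mono}(\rho)]$ over the strategies $\rho$ that equal
$\chi^{b,u,u'}$ on all cells not containing $U\cup W$. Let $\rho^{b,u,u'}$ attain
this minimum. In the new scheme,
\begin{align*}
\Pr[E\cap\operatorname{Mono}(\chi)]
&\geq\E_{u'\in[n]}\E_{(b,u)\sim T}\,\phi(f(b),g(u))\\
&\geq\E_{b,u,u'\in[n]}\Pr[E\cap\operatorname{Mono}(\rho^{b,u,u'})]-1/P .
\end{align*}
Symmetrically, we obtain strategies $\tilde\rho^{\,b,u,u'}$ for $E'$, which equal
$\chi^{b,u,u'}$ on all cells not containing $U\cup W'$.

For each triple $(b,u,u')$, combine these into one strategy for $\cS$. A cell
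containing $U\cup W$ follows $\rho^{b,u,u'}$ when $E$ holds. A cell containing
$U\cup W'$ follows $\tilde\rho^{\,b,u,u'}$ when $E'$ holds. In all other cases a
cell follows $\chi^{b,u,u'}$. Visibility and disjointness make this a
well-defined strategy. It acts as $\rho^{b,u,u'}$ on $E$, as
$\tilde\rho^{\,b,u,u'}$ on $E'$, and as $\chi^{b,u,u'}$ elsewhere. Averaging over
uniform triples gives $\val(\cS)\leq\Pr[\operatorname{Mono}(\chi)]+2/P$.

The new volume is at most $Pn^3=P^{46}$. If $E$ fails, then $u$ is uniform and
independent of $b$, so (i) fails with probability at most $2m/n$. Given any old
outcome, one of $u,u'$ is uniform and independent of the other, so (ii) fails
with probability at most $4m^2/n$. The sum is less than $1/P$.
\end{proof}

\section{The structural theorem}

\subsection{Reducing the width}

Values $y$ of $Y_j$ and $y'$ of $Y_{j'}$ are \textit{compatible} if they occur in
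a common outcome; here $j=j'$ is allowed. An \textit{assignment on
$W\subseteq[R]$} gives a value to each variable located inside $W$. It is
\textit{consistent} if every two of its values are compatible.

\begin{defn}[Encoding]
A scheme $\cS'$ \textup{encodes} $\cS$ if, for each variable $Y_j$ of $\cS$,
there is a decoding map from assignments of $\cS'$ on $F_j$ to $\Omega_j$, such
that
\begin{enumerate}[label=\textnormal{(\alph*)}]
\item every outcome of $\cS'$ decodes to an outcome of $\cS$ with the same
placement, and
\item for every $W\subseteq[R]$, every consistent assignment on $W$ decodes to a
consistent assignment on $W$.
\end{enumerate}
\end{defn}

Encoding is transitive. We first split some of the variables, while preserving
their compatibility with the others.

\begin{lem}[Splitting]\label{lem:split}
Let $\cS$ be $M$-bounded, and let $J=J_1\cup J_2$ be a partition. For $j\in J_1$,
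write $F_j=F_j^1\cup F_j^2$ with both sets nonempty. There is an
$\exp_2(M^5)$-bounded scheme with variables $Z_j^1,Z_j^2$ located at
$F_j^1,F_j^2$ for $j\in J_1$, and $Z_j$ located at $F_j$ for $j\in J_2$. It has
decoding maps $d_j(z_j^1,z_j^2)$ for $j\in J_1$ and $d_j(z_j)$ for $j\in J_2$
that satisfy \textup{(a)} and the following.
\begin{enumerate}[label=\textnormal{(\alph*)},start=3]
\item If $j\in J_1$, $j'\in J_2$, and $z_j^1,z_j^2,z_{j'}$ are pairwise
compatible, then $d_j(z_j^1,z_j^2)$ and $d_{j'}(z_{j'})$ are compatible in $\cS$.
\end{enumerate}
\end{lem}

\begin{proof}
For every $j\in J_1$ and $y\in\Omega_j$, we make the following applications of
Lemma~\ref{lem:plant}, all with $U=F_j^1$, $W=F_j^2$, and $E=\{Y_j=y\}$. The
first, called the \textit{marker} of $(j,y)$, has $E'=\emptyset$ and $W'=W$. In
addition, for every $j'\in J_2$ and every $y'\in\Omega_{j'}$ incompatible with
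$y$, there is one with $W'=F_{j'}$ and $E'=\{Y_{j'}=y'\}$. The events are visible
from the required sets, and incompatibility makes them disjoint.

There are at most $2M^4$ applications. Perform them successively, starting with
$P=M^6$ and replacing $P$ by $P^{46}$ each time. Then condition on conclusions
(i) and (ii) of all of them. The value drops by at most
$3\cdot2M^4/M^6\leq1/(2M)$, and the volume is at most
$M^{6\cdot46^{2M^4}}\leq\exp_2(M^5)$.

For $j\in J_1$, merge the variables $b$ of all applications made for $j$ into
$Z_j^1$, and their variables $u$ into $Z_j^2$. For $j'\in J_2$, merge $Y_{j'}$
and the variables $u'$ of all applications involving $j'$ into $Z_{j'}$. Delete
all other variables. The resulting scheme is $\exp_2(M^5)$-bounded.

Let $d_{j'}$ read off $Y_{j'}$. For $j\in J_1$, conclusion (i) shows that in
every outcome $Y_j$ was the unique $y$ whose marker has $(b,u)\in T$. This
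defines $d_j$ on compatible pairs, and we extend it arbitrarily. Then (a) holds.

For (c), suppose that the decoded values $y$ and $y'$ are incompatible. Let
$b,u,u'$ be the entries of $z_j^1,z_j^2,z_{j'}$ belonging to the application for
$(j,y,j',y')$, and let $T$ be its relation. The values $z_j^1$ and $z_j^2$ occur
in an outcome with $Y_j=y$, so $(b,u)\in T$. The values $z_j^1$ and $z_{j'}$
occur in an outcome with $Y_{j'}=y'$, so $(b,u')\in T$. By (ii), no outcome
contains both $z_j^2$ and $z_{j'}$, a contradiction.
\end{proof}

Put $\Lambda(x)=\exp_2(x^{10})$.

\begin{lem}[Halving]\label{lem:halve}
Let $w$ be a positive integer. Every $M$-bounded scheme of width at most $2w$ is
encoded by a $\Lambda(\Lambda(M))$-bounded scheme of width at most $w$.
\end{lem}

\begin{proof}
Write each $F_j$ as the union of two nonempty sets of size at most $w$. Add a
duplicate $Y_j^*=Y_j$ of each variable, at the same location; the scheme is now
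$M^2$-bounded. Apply Lemma~\ref{lem:split}, splitting the original variables.
This produces variables $Z_j^1,Z_j^2,Z_j^*$. Apply it again, splitting only the
variables $Z_j^*$. The result has the stated width and is
$\Lambda(\Lambda(M))$-bounded. We decode $Y_j$ by first recovering $Z_j^1$ and
$Z_j^2$, so (a) holds.

Take a consistent assignment on $W$, and consider the indices $j$ with
$F_j\subseteq W$. Undoing the second splitting gives values $z_j^1,z_j^2,z_j^*$.
Any two unstarred values are compatible by (a), and a starred value is compatible
with an unstarred one by (c). Undoing the first splitting gives values $y_j$ and
$y_j^*$, and (c) shows that $y_j$ is compatible with $y_{j'}^*$ for all $j,j'$.
The case $j=j'$ forces $y_j=y_j^*$. Hence the values $y_j$ are pairwise
compatible, which proves (b).
\end{proof}

\subsection{From schemes to structures}

\begin{proof}[Proof of Theorem~\ref{thm:structures}]
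For a placement $\iota$, let $B_\iota$ be the ordered structure on $[R]$ whose
relations are the images under $\iota$ of the relations of $B$. Define a scheme
$\cS$ by choosing $\iota$ uniformly and setting $Y_W=B_\iota[W]$ for every
nonempty $W\subseteq[R]$. The range of $Y_W$ is its set of possible values, and
its location consists of the first $\min\{|W|,a+1\}$ elements of $W$.

A cell $X$ sees precisely the variables $Y_W$ with $W\subseteq X$. If
$X=\iota(A')$ for a copy $A'$ of $A$, this view is determined by $X$ and $A$.
Every strategy thus induces an $r$-colouring of the cells, and the choice of $R$
gives $\val(\cS)\geq1/\binom Rk$. Since $k>a$, we have $R\geq3$ and
$r<\binom Ra$. It follows that $\cS$ is $M_0$-bounded for $M_0=2^{R2^R}$.

The width of $\cS$ is at most $a+1\leq2^t$. After $t$ applications of
Lemma~\ref{lem:halve}, we obtain an $M$-bounded scheme $\cS^*$ of width one that
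encodes $\cS$, where $M$ is the $2t$th iterate of $\Lambda$ at $M_0$. We have
$\Lambda(x)^{11}\leq\exp_2(x^{11})$ for $x\geq2$, and $M_0^{11}\leq\exp_4(R)$.
Hence $M^{11}\leq\exp_{4t+4}(R)$.

An outcome of $\cS^*$ determines pairs $x_1,\dots,x_R$, where $x_i$ consists of
the index $i$ and the values located at $\{i\}$. The vertices of $C$ are the
pairs $x_i$ that occur in an outcome with $i\in\im\iota$. Order them by index,
breaking ties arbitrarily. There are at most $RM\leq\exp_{4t+4}(R)$ of them.

Call a nonempty set $S$ of vertices \textit{linked} if every two of its members
occur in a common outcome. Its members then have distinct indices, forming a set
$W$, and $S$ is a consistent assignment on $W$. Let $D(S)$ be the decoded value
of $Y_W$, transported from $W$ to $S$. By (b), the decoded values of $Y_W$ and
$Y_{W'}$ are compatible for every nonempty $W'\subseteq W$. Therefore
\begin{equation}\label{eq:decode}
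D(S)\cong B_\iota[W]\ \text{ for some }\iota,
\qquad
D(S')=D(S)[S']\ \text{ for }\emptyset\neq S'\subseteq S.
\end{equation}
Put a tuple in a relation of $C$ if its set $S$ of entries is linked and the
tuple lies in the corresponding relation of $D(S)$. By \eqref{eq:decode}, we have
$C[S]=D(S)$ for every linked set $S$.

In every outcome, the set $\{x_i:i\in\im\iota\}$ is linked, and by (a) it induces
a copy of $B$. In particular, every one-vertex substructure of $C$ embeds in $B$.
If $C[S]$ is irreducible and $|S|\geq2$, then $S$ is linked, so
$C[S]\cong B_\iota[W]$ for some $\iota$. Every element of $W$ lies in a tuple of
$B_\iota$. Thus $W\subseteq\im\iota$, and $C[S]$ embeds in $B$.

Finally, colour the copies of $A$ in $C$ with $r$ colours. The view of a cell $X$
in $\cS^*$ determines $\{x_i:i\in X\}$. Give the cell the colour of this set if
it is a copy of $A$ in $C$, and colour $1$ otherwise. Since $\val(\cS^*)>0$, this
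strategy is monochromatic on some outcome. The corresponding copy of $B$ is the
one required.
\end{proof}

\part{Applications}

\section{Forbidden substructures and tower height}

We use two classical estimates, valid for fixed $a\geq2$ and $r$ and all large
$k$ \cite{ER,GRS}:
\begin{equation}\label{eq:classical}
R_a(k;r)\leq\exp_{a-1}(C_{a,r}k),
\qquad
R_a(k;4)\geq\exp_{a-1}(c_ak),
\end{equation}
where $C_{a,r}$ and $c_a$ are positive constants. Put
$\kappa(a)=a+4\lceil\log_2(a+1)\rceil+3$.

\begin{cor}[Forbidden irreducible substructures]\label{cor:classes}
Let $\mathcal K$ be a class of structures defined by forbidding a family of
irreducible induced substructures. Let $A,B\in\mathcal K$ be ordered, with
$a\geq2$ and $k\geq a$ vertices. Then there is an ordered $C\in\mathcal K$ with
at most $\exp_{\kappa(a)}(O_{a,r}(k))$ vertices such that every $r$-colouring of
the copies of $A$ in $C$ is constant within some copy of $B$.
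\end{cor}

\begin{proof}
Combine Theorem~\ref{thm:structures} with \eqref{eq:classical}. A forbidden
substructure of $C$ would be irreducible, and hence would embed in $B$.
\end{proof}

\begin{cor}[Colouring cliques]
Let $H$ be a graph on $k$ vertices and let $2\leq a\leq\omega(H)$. There is a
graph $G$ with $\omega(G)=\omega(H)$ and at most
$\exp_{\kappa(a)}(O_{a,r}(k))$ vertices such that every $r$-colouring of the
copies of $K_a$ in $G$ is constant within some induced copy of $H$.
\end{cor}

\begin{proof}
Order $H$ arbitrarily and use one binary relation. Apply
Corollary~\ref{cor:classes}, forbidding a loop, an arc without its reverse, and
$K_{\omega(H)+1}$. All three are irreducible.
\end{proof}

Let $\eta(a)$ be the least integer $j$ such that, for every fixed $r$, we have
$N(A,B;r)\leq\exp_j(O_{a,r}(k))$ for all ordered structures $A$ and $B$ with $a$
and $k\geq a$ vertices.

\begin{cor}[Tower height of the \NR{} theorem]
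For every $a\geq2$,
\[
a-1\leq\eta(a)\leq a+4\lceil\log_2(a+1)\rceil+3 .
\]
\end{cor}

\begin{proof}
The upper bound follows from Theorem~\ref{thm:structures} and
\eqref{eq:classical}. If all relations of $A$ and $B$ are empty, then
$N(A,B;r)=R_a(k;r)$, and \eqref{eq:classical} gives the lower bound.
\end{proof}

\end{document}
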